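\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\sHom}{\mathcal{H}om}

\begin{document}

\title{Integral Hecke operators and shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

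\keywords{Shtukas, Hecke operators, coherent cohomology, affine Grassmannians, Cohen--Macaulay sheaves}

\begin{abstract}
We prove the function field version of the Fakhruddin--Pilloni conjecture. The normalized spherical Hecke algebra at a place $v$ acts on the coherent cohomology of moduli of shtukas with minuscule legs, integrally across the locus where the legs meet $v$. This holds for all reductive groups unramified at $v$, in all weights and all characteristics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The Hecke operator $T_p$ on elliptic modular forms of positive weight is a sum over isogenies divided by $p$. In spite of this denominator it acts on the coherent cohomology of the integral modular curve, torsion included. In this paper we construct all such normalized operators on moduli spaces of shtukas.

Fakhruddin and Pilloni \cite{FP} predicted the denominators for Shimura varieties of hyperspecial level, building on estimates of V.~Lafforgue \cite{L1}. Let $\sV_\kappa$ be the automorphic bundle of weight $\kappa$ and let $\infty(\kappa)$ be the dominant Weyl conjugate of $-\kappa-\rho$. Let $f_\lambda = p^{\la \lambda,\rho \ra}[V_\lambda]$ be the Satake basis of the Hecke algebra, scaled to have leading coefficient one. Their conjecture is that the algebra generated by the elements
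\begin{equation}\label{eq:FP}
p^{\la \lambda,\, \infty(\kappa)-\rho \ra} f_\lambda
\end{equation}
acts on the integral coherent cohomology of $\sV_\kappa$.

They prove this for Hilbert modular varieties, extending work of Emerton, Reduzzi and Xiao \cite{ERX}. For symplectic groups, and for unitary groups at split places, they construct the operators with $\lambda$ minuscule but leave open whether these commute in general. Their method uses Cohen--Macaulay integral models of the Hecke correspondences, which the theory of parahoric level supplies for minuscule $\lambda$.

Other coweights raise a second difficulty. The function $f_\lambda$ is then supported on several double cosets, and in irregular weight the separate terms of (\ref{eq:FP}) need not be integral. One has to show that their poles cancel.

We solve the same problem over a function field, for every $\lambda$. The conjecture in \cite{FP} is stated for Shimura varieties, and we do not prove that statement. Section \ref{sec:shimura} explains where our argument needs equal characteristic.

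\subsection{Shtukas and Hecke operators}

Let $X$ be a moduli stack of {\bf shtukas} with minuscule legs, for a group which is reductive at a place $v$. It is smooth over a ring $O = k[[t_1,\dots,t_r]]$ with one variable for each leg. Let $I$ be the set of legs which specialize to $v$. The variables $t_i$ with $i \in I$ play the role of $p$.

An automorphic bundle $\sV$ on $X$ has one weight $\kappa_i$ for each leg. The coefficients have characteristic $p$, and there $f_\lambda$ becomes the characteristic function $S_\lambda$ of a Schubert variety. So the {\bf normalized Hecke operators} are
\begin{equation}\label{eq:normalized}
\prod_{i \in I} t_i^{\la \lambda,\, \infty(\kappa_i)-\rho \ra} \cdot S_\lambda .
\end{equation}
Our main result (Theorem \ref{thm:main}) is that each of them extends uniquely to a cohomological correspondence over $O$, and that the algebra they span acts on $R\Gamma(X,\sV)$. The group need not be split at $v$, the weights need not be regular, and any number of legs may meet $v$ at once. When $X$ is proper we deduce a Newton above Hodge inequality for the Hecke eigenvalues (Corollary \ref{cor:newton}).

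All we need to know about the special fibre of a Hecke correspondence is its dimension. We realize the correspondence as a Frobenius fixed locus in a larger space $M$, which parametrizes commuting modifications at $v$ and at the legs. On $M$ the smaller double cosets do not meet the generic points of the special divisors. The required divisibility can therefore be checked on a smooth open subset, and it extends to $M$ by the $S_2$ property. A trace then carries it to the fixed locus and produces the cancellation between double cosets.

Several of these ideas appear elsewhere. For $GL_n$ and minuscule $\lambda$, the space $M$ is modelled on the fibre product of a stratified Atiyah flop. Cautis \cite{C} describes kernels on that fibre product by their multiplicities along the components of the central fibre, followed by $S_2$ extension, and we use this technique for a section of the dualizing sheaf. The resulting map is a form of the renormalized $r$-matrix of Cautis and Williams \cite{CW}. Its order of vanishing is found as in the minuscule calculations of \cite{FP}. Expressing Hecke operators through Frobenius and a commutativity constraint goes back, for $\ell$-adic sheaves, to V.~Lafforgue \cite{L2} and Xiao--Zhu \cite{XZ}. Our local terms are those of the coherent fixed point formula in characteristic $p$ \cite{Fu}.

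\subsection{Outline}

Section \ref{sec:prelim} introduces the moduli spaces and collects what we need about dualizing sheaves. In section \ref{sec:comm} we bound dimensions and construct the commutation map on $M$ (Theorem \ref{thm:r}). In section \ref{sec:hecke} we take its trace and prove Theorem \ref{thm:main}. Section \ref{sec:remarks} contains examples, the bound on eigenvalues and a comparison with Shimura varieties.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Let $C$ be a smooth projective geometrically connected curve over a finite field $\F_q$ of characteristic $p$, and put $k = \overline{\F}_q$. For an $\F_q$-scheme $S$ we write $\sigma$ for the endomorphism of $C \times S$ given by the $q$-Frobenius of $S$. Let $\sG$ be a smooth affine group scheme over $C$ which is connected reductive over a dense open subset $C'$. Level structures outside $C'$ are included by varying $\sG$.

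For $y \in C'(k)$ the group $\sG$ is constant on the formal disc at $y$, with fibre $G_y$. Fix a closed point $v \in C'$ with uniformizer $z$. The affine Grassmannian of modifications along $v$ is an ind-scheme over $\F_q$. Over $k$ it is the product of the affine Grassmannians of the groups $G_y$ with $y$ above $v$. Choose a Borel subgroup and a maximal torus in each $G_y$, compatibly with Frobenius for $y$ above $v$.

For a cocharacter $\nu = (\nu_y)_{y \mid v}$, the orbit $\Gr^\nu$ of $z^\nu$ under the positive loop group has dimension
$$\|\nu\| := \sum_{\alpha > 0} |\la \nu,\alpha \ra|.$$
Let $\Lambda^+$ be the monoid of dominant Frobenius invariant cocharacters. It indexes the double cosets $T_\lambda$ in the spherical Hecke algebra at $v$. For $\lambda \in \Lambda^+$ the closure $Y_\lambda$ of $\Gr^\lambda$ is a projective variety over $\F_q$. We denote by
$$S_\lambda = \sum_{\nu \in \Lambda^+,\ \nu \le \lambda} T_\nu$$
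the characteristic function of $Y_\lambda(\F_q)$.

The normalization $\widetilde{Y}_\lambda$ is Cohen--Macaulay, and $\widetilde{Y}_\lambda \to Y_\lambda$ is a universal homeomorphism which is an isomorphism over $\Gr^\lambda$ (see \cite{Fa, PR} and, for small $p$, \cite{HLR}).

The following is a known form of the mod $p$ Satake isomorphism (compare \cite{He, Ca}).

\begin{Lemma}\label{lem:satake}
In the Hecke algebra with coefficients in $\F_p$ we have $S_\lambda * S_{\lambda'} = S_{\lambda+\lambda'}$.
\end{Lemma}
\begin{proof}
Let $f_\lambda$ be the trace of Frobenius on the intersection complex of $Y_\lambda$, normalized to equal $1$ on $\Gr^\lambda$. The stalks vanish in odd degrees and are one dimensional in degree zero. In degree $2j$ the eigenvalues are $q^j$ times roots of unity. Hence $f_\lambda \equiv S_\lambda$ modulo $p$. The geometric Satake equivalence (see \cite[\S 5.6]{Z}) gives
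$$f_\lambda * f_{\lambda'} = f_{\lambda+\lambda'} + \sum_{\nu < \lambda+\lambda'} q^{\la \lambda+\lambda'-\nu,\rho \ra} m_\nu f_\nu$$
with integers $m_\nu$. All the exponents are positive integers.
\end{proof}

\subsection{Shtukas}

Fix points $y_1,\dots,y_r \in C'(k)$, not necessarily distinct, and dominant minuscule cocharacters $\mu_i$ of $G_{y_i}$. Let $O = k[[t_1,\dots,t_r]]$ be the completed local ring of $C_k^r$ at $(y_1,\dots,y_r)$, and let $x_i \in C(O)$ be the tautological points. Put $I = \{ i : y_i \mid v \}$. For $i \in I$ we take $t_i = z(x_i)$. We set
$$t := \prod_{i \in I} t_i,$$
and a superscript $\circ$ always denotes the locus where $t$ is invertible.

The stack $X$ over $O$ classifies chains of $\sG$-bundles
$$\sE_0 \dashrightarrow \sE_1 \dashrightarrow \dots \dashrightarrow \sE_r \cong \sigma^* \sE_0$$
in which $\sE_{i-1}$ is a modification of $\sE_i$ of type $\mu_i$ along $x_i$. Such a modification is the same as a reduction of $\sE_i|_{x_i}$ to a parabolic subgroup $P_i$. The tangent weights of $G_{y_i}/P_i$ at its base point are the roots $\alpha$ with $\la \mu_i,\alpha \ra = 1$. Write $d_i = \dim G_{y_i}/P_i$ and $d = \sum_i d_i$.

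We use two standard facts (\cite{V, L2}; for general $\sG$ see \cite{AH, AHa}).
\begin{enumerate}
\item[(X1)] The stack $X$ is a separated Deligne--Mumford stack, smooth over $O$ of relative dimension $d$.
\item[(X2)] It is \'etale locally isomorphic to the space of chains with $\sE_r$ fixed, compatibly with the bundles on any given thickening of $v$ and the legs. In particular its relative tangent vectors are the first order deformations of the chain which keep $\sE_r$ constant.
\end{enumerate}

Let $L_i$ be the Levi quotient of $P_i$ and let $\kappa_i$ be an $L_i$-dominant weight. Choose a finite dimensional representation $V_i$ of $L_i$ whose weights lie in the convex hull of the $W_{L_i}$-orbit of $\kappa_i$. The Weyl, dual Weyl and simple modules of highest weight $\kappa_i$ are examples. The $P_i$-reduction turns $V_i$ into a vector bundle on $X$. We let $\sV$ be the tensor product of these $r$ bundles.

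Let $\infty(\kappa_i)$ be the dominant Weyl conjugate of $-\kappa_i-\rho$. For $\lambda \in \Lambda^+$ and $i \in I$ put
$$n_i(\lambda) := \la \lambda_{y_i}, \infty(\kappa_i)-\rho \ra \in \mathbb{Z}, \qquad t^{n(\lambda)} := \prod_{i \in I} t_i^{n_i(\lambda)}.$$
The exponents are additive in $\lambda$. So by Lemma \ref{lem:satake}
$$\sH^{\mathrm{int}}_\kappa := \bigoplus_{\lambda \in \Lambda^+} O \cdot t^{n(\lambda)} S_\lambda$$
is an $O$-subalgebra of the Hecke algebra with coefficients in $O[1/t]$.

\subsection{Hecke correspondences}\label{sec:corr}

Fix $\lambda \in \Lambda^+$ and write $Y = Y_\lambda$. Let $D$ be the stack of commutative diagrams
\begin{equation}\label{eq:diagram}
\begin{array}{ccccccc}
\sE'_0 & \dashrightarrow & \sE'_1 & \dashrightarrow & \cdots & \dashrightarrow & \sE'_r \\
\downarrow & & \downarrow & & & & \downarrow \\
\sE_0 & \dashrightarrow & \sE_1 & \dashrightarrow & \cdots & \dashrightarrow & \sE_r.
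\end{array}
\end{equation}
Here the lower row is a point of $X$ and the upper row is a chain of the same type, with no Frobenius structure. The vertical maps are modifications along $v$ which lie in $Y$. Commutativity is a closed condition, so $D \to X$ is representable and proper.

The two rows give bundles $\sV'$ and $\sV$ on $D$. On $D^\circ$ the legs avoid $v$, and the vertical maps induce an isomorphism
$$\varphi : \sV' \xrightarrow{\sim} \sV.$$
We denote by $M$ the scheme theoretic closure of $D^\circ$ in $D$.

The Hecke correspondence $Z_\lambda \subset D$ is the closed substack on which the last column is $\sigma^*$ of the first. On it the upper row is also a shtuka. The lower and upper rows give maps $p_1,p_2 : Z_\lambda \to X$.

The map $(p_1,p_2)$ is unramified. Indeed, given both rows, the vertical maps are determined by their pullback under $\sigma$, which is constant in a first order deformation. By Lang's theorem $p_1 : Z_\lambda^\circ \to X^\circ$ is finite \'etale with fibre $Y(\F_q)$. Summing $\varphi$ over its fibres defines the usual action of $S_\lambda$ on $R\Gamma(X^\circ,\sV)$.

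We often replace $X$ by an affine \'etale chart $U$ on which $\sE_0$ is trivialized along a large thickening of $v$, and keep the same names for $D$, $M$ and $Z_\lambda$. This also trivializes $\sE_r = \sigma^* \sE_0$ there. The first and last columns then define maps
$$a,b : D \to Y, \qquad \text{and} \qquad Z_\lambda = \{ b = \Fr \circ a \},$$
where $\Fr$ is the $q$-Frobenius of $Y$. Each of $a$ and $b$ identifies $D^\circ$ with $U^\circ \times Y$. The two identifications differ by the action of a point of the positive loop group.

\subsection{Extensions of sections of dualizing sheaves}

Let $U$ be smooth over $O$ and let $W$ be a closed subscheme of a smooth $U$-scheme $N$ of relative dimension $e$. Suppose that $W$ has codimension at least $c$. The relative dualizing complex of $W$ over $U$ then lies in degrees $\ge c-e$, and we write
$$\omega_{W/U} := \mathcal{E}xt^c_N(\sO_W,\omega_{N/U})$$
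for its cohomology in degree $c-e$. In our applications $e-c$ is the relative dimension of $W^\circ$ over $U^\circ$.

\begin{Lemma}\label{lem:S2}
Keep this notation.
\begin{enumerate}
\item The sheaf $\omega_{W/U}$ is the subsheaf of $\sH^c_W(\omega_{N/U})$ killed by the ideal of $W$.
\item A section of $\sH^c_W(\omega_{N/U})$ whose support has codimension greater than $c$ in $N$ is zero.
\item If $\sF$ is coherent on $W$, then sections of $\sHom(\sF,\omega_{W/U})$ extend uniquely across closed subsets of codimension at least $c+2$ in $N$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $N$ is regular, the local cohomology of a line bundle along a closed subset vanishes in degrees below its codimension. This gives (1). Applied to a closed subset $W' \subset W$, together with the long exact sequence of local cohomology, it gives (2) and the extension property for $\sH^c_W(\omega_{N/U})$. Statement (3) follows by taking a local presentation of $\sF$ as a module on $N$.
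\end{proof}

\section{The commutation map}\label{sec:comm}

\subsection{The spaces $D$ and $Z_\lambda$}

We first study a single square of (\ref{eq:diagram}) whose leg lies at $v$. In the next lemma $G$ is a reductive group over an algebraically closed field $\Omega$, $\mu$ is a minuscule cocharacter and $\nu$ is any cocharacter. The group
$$H := G(\Omega[[z]]) \cap z^\nu G(\Omega[[z]]) z^{-\nu}$$
acts on $\Gr^\mu \times z^\nu \Gr^\mu$. This product parametrizes the squares with a given right side. The inequality below is a case of the semismallness of convolution.

\begin{Lemma}\label{lem:square}
Every $H$-orbit contains a point $(z^u,z^{\nu+u'})$ with $u,u' \in W\mu$. Put $\nu' = \nu+u'-u$, the relative position of the left side. The orbit has dimension at most
$$\|\mu\| + \tfrac12 \big( \|\nu'\|-\|\nu\| \big).$$
If equality holds and $\nu'$ is conjugate to $\nu$, then $u = u'$.
\end{Lemma}
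\begin{proof}
Two vertices of the building in minuscule relative position lie in the closure of one alcove. So the four corners of a square lie in one apartment. The group $H$ is transitive on the apartments containing the two given corners \cite[\S 7.4]{BT}. This proves the first claim.

For a root $\alpha$, let $\ell,\ell',m,m'$ be its values on $\nu,\nu',u,u'$. The stabilizer of $(z^u,z^{\nu+u'})$ contains the positive loops of the torus. Its intersection with the $\alpha$-root subgroup of $H$ has codimension
$$\max(0,\ell,m,\ell+m')-\max(0,\ell).$$
So $\alpha$ and $-\alpha$ together contribute $\operatorname{diam}\{0,\ell,m,\ell+m'\}-|\ell|$. The closed path $0,m,\ell+m',\ell,0$ in $\mathbb{R}$ has steps $m,\ell',-m',-\ell$, and its length is at least twice its diameter. The contribution is therefore at most
$$\tfrac12 \big( |m|+|m'|+|\ell'|-|\ell| \big).$$
Summing over positive roots gives the bound.

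Suppose $\ell > 0 > \ell'$ for some root. Since $|m|,|m'| \le 1$, this forces $\ell = m = 1$ and $\ell' = m' = -1$. The path then has length $4$ and diameter $1$, so the bound is strict. Hence in the case of equality no root separates $\nu$ from $\nu'$ strictly, and the two lie in one closed Weyl chamber. If they are conjugate they are equal.
\end{proof}

\begin{Proposition}\label{prop:dim}
Consider fibres over a geometric point of $\Spec O$.
\begin{enumerate}
\item The fibre of $D$ has dimension at most $d+\|\lambda\|$. Its part where $b \notin \Gr^\lambda$ has dimension less than $d+\|\lambda\|$.
\item The fibre of $Z_\lambda$ has dimension at most $d$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Stratify by the relative positions $\nu_0,\dots,\nu_r$ of the columns of (\ref{eq:diagram}). Fix the last column, and let $\Delta$ be the space of diagrams with these positions which end in it, with no Frobenius structure on either row.

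We build such a diagram from right to left. If $x_i$ is not above $v$, the $i$-th square is determined by $\sE_{i-1}$. It adds $d_i$ to the dimension, and $\nu_{i-1} = \nu_i$. If $x_i$ is above $v$, Lemma \ref{lem:square} shows that it adds at most $d_i + \frac12(\|\nu_{i-1}\|-\|\nu_i\|)$. Thus
\begin{equation}\label{eq:Delta}
\dim \Delta \le d + \tfrac12 \big( \|\nu_0\|-\|\nu_r\| \big).
\end{equation}
By (X2) the corresponding stratum of $D$ has dimension at most
$$\|\nu_r\|+\dim \Delta \le d + \tfrac12 \big( \|\nu_0\|+\|\nu_r\| \big).$$
This proves (1).

On $Z_\lambda$ the cocharacter $\nu_r$ is a Frobenius conjugate of $\nu_0$, so (\ref{eq:Delta}) reads $\dim \Delta \le d$. Let $W$ be a smooth subvariety of a stratum of $Z_\lambda$. \'Etale locally on $W$, the first column is isomorphic to a constant one along any given finite subscheme of the curve. Pulling this isomorphism back by $\sigma$ makes the last column constant along a large thickening of $v$ and the legs. We get a morphism $W \to \Delta$.

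Along a tangent vector of $W$ this trivialization is the canonical one of a Frobenius pullback. So by (X2) a tangent vector killed by $W \to \Delta$ is killed by both $p_1$ and $p_2$, and hence is zero. It follows that $\dim W \le \dim \Delta \le d$.
\end{proof}

\begin{Corollary}\label{cor:divisors}
Let $\xi$ be a point of codimension one in $M$ at which $t$ vanishes. Then $\xi$ lies over the generic point of $\{ t_i = 0 \}$ for some $i \in I$, and $b(\xi) \in \Gr^\lambda$.
\end{Corollary}
\begin{proof}
Let $s \in \Spec O$ be the image of $\xi$ and let $h \ge 1$ be its codimension. Every component of $M$ dominates $\Spec O$ with generic fibre of dimension $d+\|\lambda\|$. By the dimension formula, the residue field of $\xi$ has transcendence degree $d+\|\lambda\|+h-1$ over that of $s$. Now apply Proposition \ref{prop:dim}(1).
\end{proof}

\subsection{The map $R$}

We work over a chart $U$ as in section \ref{sec:corr}. Let $\sA$ and $\sB$ be the pushforwards to $Y$ of the structure sheaf and the dualizing sheaf of $\widetilde{Y}$. They are Cohen--Macaulay and dual to each other under the trace pairing
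$$\sA \otimes \sB \to \omega_Y.$$
Over $\Gr^\lambda$ they equal $\sO_Y$ and $\omega_Y$.

On $M^\circ$ both $a^*\sA$ and $b^*\sA$ are the structure sheaf of the normalization, and $b^*\omega_Y = \omega_{M^\circ/U^\circ}$. The trace pairing and $\varphi$ therefore give a map
$$R^\circ : a^*\sA \otimes b^*\sB \otimes \sV' \to \sV \otimes \omega_{M/U} \qquad \text{on } M^\circ.$$

\begin{Theorem}\label{thm:r}
The map $t^{n(\lambda)} R^\circ$ extends uniquely to a map $R$ on $M$.
\end{Theorem}
\begin{proof}
By Lemma \ref{lem:S2} it suffices to extend it over each point $\xi$ as in Corollary \ref{cor:divisors}. Let $t_i$ be the variable which vanishes at $\xi$. In this proof we write $G,P,L,\mu,\kappa,\lambda$ for $G_{y_i},P_i,L_i,\mu_i,\kappa_i,\lambda_{y_i}$.

{\bf Step 1.} We describe $M$ near $\xi$. All legs other than the $i$-th avoid $v$ there. So the lower row and $b$ determine $\sE'_j$ for $j \ge i$, and the rest of the diagram is determined by $\sE'_{i-1}$. Thus $M$ is closed in a $G/P$-bundle over an open subset of $U \times \Gr^\lambda$.

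Pass to the smooth cover of this open subset which parametrizes trivializations of $\sE_i$, along a large thickening of $y_i$ and $x_i$, such that $\sE'_i = z^\lambda \sE_i$. The modifications $\sE_{i-1}$ and $\sE'_{i-1}$ are now points $\eta$ and $\eta'$ of $G/P$. Where $t_i \ne 0$ they satisfy
$$\eta = \lambda(t_i) \eta',$$
and the $i$-th factor of $\varphi$ is the action of $\lambda(t_i)$ on the homogeneous bundle defined by $V_i$. The other factors of $\varphi$ are isomorphisms near $\xi$.

By (X2) we can move $\sE_{i-1}$ arbitrarily to first order while keeping $\sE_i$ and $\sE'_i$ fixed. So the map $\eta$ to $(G/P)_O$ is smooth. Closure commutes with flat base change. Hence, on our cover, $M$ is a smooth base change of
$$\Gamma := \overline{\{ \eta = \lambda(t_i)\eta' \}} \subset G/P \times G/P \times \Spec k[[t_i]].$$
The generic points above $\xi$ map to generic points of the special fibre $\Gamma_0$.

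{\bf Step 2.} Let $\Gamma'$ be the closure of one of these points in $\Gamma_0$. It has dimension $d_i$. We use the notation of Lemma \ref{lem:square} with $\nu = \lambda$. The connected group $H$ acts on $\Gamma$ by evaluation at $z = t_i$, so it preserves $\Gamma'$. It has finitely many orbits there, and one of them is dense.

The left side $\nu'$ of this orbit is bounded by $\lambda$, so $\|\nu'\| \le \|\lambda\|$ with equality only if $\nu'$ is conjugate to $\lambda$. Since the orbit has dimension $d_i = \|\mu\|$, Lemma \ref{lem:square} gives $\nu' = \lambda$ and $u = u'$. Hence $a(\xi) \in \Gr^\lambda$, and $\Gamma'$ contains the point $(wP,wP)$ for some $w \in W$.

{\bf Step 3.} The big cell around $wP$ has root coordinates $\eta_\alpha$, where $\la w\mu,\alpha \ra = 1$. In the product of two such cells $\Gamma$ is the closure of the locus
$$\eta_\alpha = t_i^{\la \lambda,\alpha \ra} \eta'_\alpha .$$
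This closure is smooth over $k[[t_i]]$. Its coordinates are the $\eta'_\alpha$ with $\la \lambda,\alpha \ra \ge 0$ and the $\eta_\alpha$ with $\la \lambda,\alpha \ra < 0$.

Near $\xi$ we have $a^*\sA = \sO$ and $b^*\sB = b^*\omega_Y$. So $R^\circ$ is the product of $\varphi$ with the Jacobian of $M \to U \times Y$, which is pulled back from the Jacobian of the projection $\eta$ on $\Gamma$.

Put $\chi = w^{-1}\lambda$. We may change $w$ by an element of $W_L$ so that $\chi$ is $L$-antidominant. Let $\Phi_n$ be the set of positive roots outside $L$. The Jacobian vanishes to order
$$\sum_{\alpha \in \Phi_n} \max(0,\la \chi,\alpha \ra) = \sum_{\alpha > 0} \max(0,\la \chi,\alpha \ra) = \la \lambda,\rho \ra + \la \chi,\rho \ra .$$
Trivialize the homogeneous bundle on the big cell by its fibre at $wP$. Then $\lambda(t_i)$ acts diagonally, with exponents $\la \chi,\kappa' \ra$ for the weights $\kappa'$ of $V_i$. Each of these is at least $\la \chi,\kappa \ra$. So the order of $R^\circ$ at $\xi$ is at least
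$$\la \lambda,\rho \ra + \la \chi,\kappa+\rho \ra \ \ge\ \la \lambda,\rho \ra - \la \lambda,\infty(\kappa) \ra = -n_i(\lambda),$$
as required.
\end{proof}

\section{Integral Hecke operators}\label{sec:hecke}

Let $\overline{Z}_\lambda$ be the scheme theoretic closure of $Z_\lambda^\circ$ in $Z_\lambda$. As in \cite{FP}, a cohomological correspondence on it is a morphism $p_2^*\sV \to p_1^!\sV$. This is the same as a section of $\sHom(\sV',\sV) \otimes \omega_{\overline{Z}_\lambda/X}$. Since $p_1$ is representable and proper, it induces an endomorphism
$$R\Gamma(X,\sV) \to R\Gamma(\overline{Z}_\lambda,p_2^*\sV) \to R\Gamma(\overline{Z}_\lambda,p_1^!\sV) \to R\Gamma(X,\sV).$$
On $Z_\lambda^\circ$ we have $p_1^! = p_1^*$, and $\varphi$ is the correspondence which induces $S_\lambda$.

\begin{Theorem}\label{thm:main}
For every $\lambda \in \Lambda^+$, the map $t^{n(\lambda)}\varphi$ extends uniquely to a cohomological correspondence $c_\lambda$ on $\overline{Z}_\lambda$. These correspondences define a homomorphism of $O$-algebras
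$$\sH^{\mathrm{int}}_\kappa \to \End_{D(O)} \big( R\Gamma(X,\sV) \big)$$
which is compatible with the usual Hecke action on $R\Gamma(X^\circ,\sV)$.
\end{Theorem}
\begin{proof}
Uniqueness follows from Lemma \ref{lem:S2}(2). So existence is a local question. We work over a chart $U$, near a point of $\overline{Z}_\lambda \subset M$. After trivializing $\sV$ and $\sV'$ we can treat each matrix entry of $R$ separately, and we drop these bundles from the notation.

{\bf Step 1.} We move $R$ to a smooth ambient space. Choose an affine open subset of $Y$, defined over $\F_q$, which contains the image of our point under $a$. It also contains the image under $b$. Embed it as a closed subscheme of $\A = \A^e_{\F_q}$ and regard $\sA$ and $\sB$ as perfect complexes on $\A$. Since $\widetilde{Y}$ is Cohen--Macaulay,
\begin{equation}\label{eq:dual}
\sB[\|\lambda\|] \cong R\sHom_{\A}(\sA,\omega_{\A}[e]).
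\end{equation}

After shrinking $M$, choose a closed embedding
$$M \subset N := \A \times \A \times \A^{e'} \times U$$
whose first two components are $a$ and $b$. We use the same letters for the two projections of $N$. Put $m = e+e'$, and let $\omega_b$ be the relative canonical bundle of $N$ over $\A \times U$ via $b$. Composing $R$ with natural maps gives
$$La^*\sA \otimes^L Lb^*\sB[\|\lambda\|] \to \omega_{M/U}[\|\lambda\|] \to R\underline{\Gamma}_M(\omega_{N/U})[e+m].$$
By (\ref{eq:dual}) this is the same as a morphism
$$\psi : La^*\sA \to R\underline{\Gamma}_M(Lb^*\sA \otimes \omega_b)[m].$$

{\bf Step 2.} We take a trace. The subscheme
$$N_0 := \{ b = \Fr \circ a \} \subset N$$
is smooth over $U$ of relative dimension $m$, and $\omega_b|_{N_0} = \omega_{N_0/U}$. The intersection $Z := M \cap N_0$ is contained in $Z_\lambda$ and agrees with it over $U^\circ$. By Proposition \ref{prop:dim}(2), $Z$ has codimension at least $m$ in $N_0$, and $Z \cap \{ t = 0 \}$ has codimension at least $m+1$.

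The Frobenius of $\widetilde{Y}$ gives a map $L\Fr^*\sA \to \sA$ on $\A$. On $N_0$ it induces
$$Lb^*\sA = La^* L\Fr^*\sA \to La^*\sA.$$
Compose this with the derived restriction of $\psi$ to $N_0$. We obtain a morphism
$$La^*\sA \to La^*\sA \otimes^L R\underline{\Gamma}_Z(\omega_{N_0/U})[m].$$
The complex $La^*\sA$ is perfect, so this morphism has a trace
$$c \in H^m_Z(N_0,\omega_{N_0/U}).$$

{\bf Step 3.} By Lemma \ref{lem:localterm} below, the restriction of $c$ to $N_0^\circ$ is $t^{n(\lambda)}\varphi$ times the fundamental class of the \'etale $U^\circ$-scheme $Z^\circ$. Let $f$ be a function which vanishes on $\overline{Z}_\lambda$. Then $fc$ is supported on $Z \cap \{ t = 0 \}$, so it is zero by Lemma \ref{lem:S2}(2). By Lemma \ref{lem:S2}(1), $c$ is a section of $\omega_{\overline{Z}_\lambda/U}$. This is the required extension $c_\lambda$.

{\bf Step 4.} The elements $t^{n(\lambda)}S_\lambda$ form an $O$-basis of $\sH^{\mathrm{int}}_\kappa$. So the $c_\lambda$ define an $O$-linear map to $\End_{D(O)}(R\Gamma(X,\sV))$. It is unital because $c_0$ is the identity, and it is multiplicative by Lemma \ref{lem:compose} below.
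\end{proof}

\begin{Lemma}\label{lem:localterm}
Over $U^\circ$, the class $c$ is $t^{n(\lambda)}\varphi$ times the fundamental class of $Z^\circ$.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:S2}(2) we may pass to a geometric generic point $\Spec \Omega$ of $U$ and complete at a point of $Z$. The construction is linear in $R$, so we may omit the factor $t^{n(\lambda)}\varphi$.

Now $b$ maps $M$ isomorphically onto $Y$. So there are functions $w_1,\dots,w_m$ such that $(b,w)$ are formal coordinates on $N$ and
$$M = \{ w = 0,\ b \in Y \}.$$
Let $g$ be the restriction of $a$ to $\{ w = 0 \}$, viewed as a map between formal germs of $\A$. On $Y$ it is the automorphism $a \circ b^{-1}$. This automorphism lifts to $\widetilde{Y}$, which gives a map $\psi_0 : Lg^*\sA \to \sA$.

The map $R^\circ$ was defined by the duality pairing between $\sA$ and $\sB$. So $\psi$ is the composite of restriction to $\{ w = 0 \}$, the map $\psi_0$, and the Gysin map given by the Koszul class
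$$\left[ \frac{dw_1 \wedge \dots \wedge dw_m}{w_1 \cdots w_m} \right].$$
On $N_0$ we have $db = 0$, so the $w_j$ are formal coordinates on $N_0$. The Koszul class therefore restricts to the fundamental class of our point. It follows that $c$ is this class multiplied by the trace of an endomorphism of the derived fibre of $\sA$. This endomorphism is induced by
$$L(\Fr \circ g)^*\sA \to Lg^*\sA \to \sA.$$

It remains to show that this trace is $1$. Let $(B,\mathfrak{m})$ and $(A,\mathfrak{n})$ be the complete local rings of $\A$ and $\widetilde{Y}$ at the point in question. The completed stalk of $\sA$ is $A$, since $\widetilde{Y} \to Y$ is bijective. The map $\Fr \circ g$ induces compatible $\Omega$-algebra endomorphisms $\theta$ of $B$ and $A$, with
$$\theta(\mathfrak{m}) \subset \mathfrak{m}^q \quad \text{and} \quad \theta(\mathfrak{n}) \subset \mathfrak{n}^q.$$
We want the alternating trace of $\theta$ on $\Tor^B_*(A,\Omega)$. It is additive in the exact sequence
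$$0 \to \mathfrak{n} \to A \to \Omega \to 0.$$

On $\Tor_j^B(\Omega,\Omega) = \bigwedge^j(\mathfrak{m}/\mathfrak{m}^2)$ the map $\theta$ is the identity for $j = 0$ and zero for $j > 0$. So $\Omega$ contributes $1$.

On $\Tor_j^B(\mathfrak{n},\Omega)$ the power $\theta^s$ factors through the natural map
$$\Tor_j^B(\mathfrak{n}^{q^s},\Omega) \to \Tor_j^B(\mathfrak{n},\Omega).$$
The $\mathfrak{n}$-adic and $\mathfrak{m}$-adic topologies on $A$ agree, and the target is killed by $\mathfrak{m}$. By the Artin--Rees lemma, applied to the Koszul complex, this map vanishes for large $s$. So $\theta$ is nilpotent on these groups and $\mathfrak{n}$ contributes $0$.
\end{proof}

The last lemma identifies a composite by the dimension of its support, as is done for Hodge cohomology in \cite{CR}.

\begin{Lemma}\label{lem:compose}
The composite of the endomorphisms induced by $c_\lambda$ and $c_{\lambda'}$ is the endomorphism induced by $c_{\lambda+\lambda'}$.
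\end{Lemma}
\begin{proof}
By base change, the composite is induced by a cohomological correspondence on the derived fibre product
$$W := \overline{Z}_\lambda \times^L_X \overline{Z}_{\lambda'}.$$
Composition of modifications gives a map $W_{\mathrm{red}} \to Z_{\lambda+\lambda'}$ over $X \times_O X$.

Since $Z_{\lambda+\lambda'}$ is unramified over $X \times_O X$, it has canonical infinitesimal neighbourhoods $Z^{(s)}$, and their union is formally \'etale over $X \times_O X$. Each $Z^{(s)}$ is representable and proper over $X$ via $p_1$. The structure sheaf of $W$ is bounded because $X$ is regular. So, over any quasi-compact open subset of $X$, our map extends canonically to a proper map $W \to Z^{(s)}$ for large $s$. Its trace pushes the composite forward to a cohomological correspondence on $Z^{(s)}$.

By Proposition \ref{prop:dim}(2) the complex $p_1^!\sV$ on $Z^{(s)}$ lies in degrees $\ge 0$. Hence correspondences on $Z^{(s)}$ are sections of a sheaf, with no higher homotopies, and the constructions over different open subsets glue. By the same proposition and Lemma \ref{lem:S2}(2), such a section is determined by its restriction to $X^\circ$.

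Over $X^\circ$ all the correspondences are finite \'etale. There the pushforward is the correspondence attached to $t^{n(\lambda)}t^{n(\lambda')} S_\lambda * S_{\lambda'}$, which is $c_{\lambda+\lambda'}$ by Lemma \ref{lem:satake}.
\end{proof}

\section{General Remarks}\label{sec:remarks}

\subsection{Cancellation between double cosets}

Take $GL_2$ with one leg at $v$, of type $\mu = (1,0)$ and weight $\kappa = (0,1)$. This is the analogue of weight one. For $\lambda = (1,-1)$ we get $n(\lambda) = -1$, so Theorem \ref{thm:main} says that
$$t^{-1} \big( T_{(1,-1)}+1 \big)$$
is an integral correspondence. If $X$ has points with $t = 0$ then $t^{-1} \cdot 1$ is not integral, and so neither is $t^{-1}T_{(1,-1)}$. The theorem thus fails for the individual double cosets.

For $GL_n$ the monoid $\Lambda^+$ is generated by minuscule elements, and such cancellations come from multiplying minuscule operators. For other groups this explanation is not available. Take a unitary group in $2m$ variables at an inert place, and let every leg in $I$ have type $(1^m,0^m)$ and weight $(0^m,m^m)$. Write $T_j$ for the double coset of $(1^j,0^{2m-2j},(-1)^j)$. For $1 \le j \le m$ the theorem says that the correspondence
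$$T_0+T_1+\dots+T_j$$
is divisible by $t^{\,jm-\lfloor j^2/2 \rfloor}$.

\subsection{Torsion and eigenvalues}

The correspondences $c_\lambda$ are $O$-linear. So $\sH^{\mathrm{int}}_\kappa$ also acts on $R\Gamma(X,\sV \otimes_O O')$ for any $O$-algebra $O'$. In particular it acts on the cohomology of the special fibre, including the classes which do not lift.

Suppose now that $X$ is proper over $O$. This happens, for instance, for the adjoint group of a sufficiently ramified division algebra \cite{Lau}. Let $\operatorname{val}$ be a valuation on an algebraic closure of the fraction field of $O$ which is non-negative on $O$.

\begin{Corollary}\label{cor:newton}
Every eigenvalue $\beta$ of $S_\lambda$ on $H^j(X,\sV) \otimes_O \operatorname{Frac}(O)$ satisfies
$$\operatorname{val}(\beta) \ \ge\ \sum_{i \in I} \la \lambda_{y_i}, \rho-\infty(\kappa_i) \ra \operatorname{val}(t_i).$$
\end{Corollary}
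\begin{proof}
The module $H^j(X,\sV)$ is finitely generated over $O$, and $t^{n(\lambda)}S_\lambda$ acts on it. So $t^{n(\lambda)}\beta$ is integral over $O$.
\end{proof}

\subsection{Shimura varieties}\label{sec:shimura}

Equal characteristic is used in two essential ways. First, modifications at $v$ are parametrized by a scheme over the base $O$, which is what allows us to form $M$. Second, the Frobenius of $Y$ acts on the coherent sheaf $\sA$ with all local terms equal to $1$, and this matches the congruence $f_\lambda \equiv S_\lambda$ modulo $p$.

For a Shimura variety the cancellation in (\ref{eq:FP}) involves the values of $f_\lambda$ modulo higher powers of $p$. A proof along the same lines would need a crystalline replacement for $\sA$ with these local terms. We do not construct one here.

\end{document}
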